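# The hard-core model on random regular graphs has its mixing threshold at fugacity one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, asymptotically in the degree $d$, the threshold for rapid mixing of the hard-core Glauber dynamics on random $d$-regular graphs with $n$ vertices. For large $d$, the relaxation time is $O(n)$ at every fugacity $\lambda\le1$, and the mixing time is exponential at every fixed $\lambda\ge1+\varepsilon$. Rapid mixing was previously known only for $\lambda=O(d^{-1/2})$. It was conjectured to persist up to the reconstruction threshold $(\log d)^{2+o(1)}$, which our lower bound disproves.

## 1. Introduction

The hard-core measure $\mu$ on a graph $G=(V,E)$ gives each independent set $\eta$ probability proportional to $\lambda^{|\eta|}$. The Glauber dynamics repeatedly resamples a uniformly chosen vertex. Its mixing time $t_{\rm mix}$ is the number of steps needed to come within total variation distance $1/4$ of $\mu$ from the worst starting state.

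**Previous results.** On arbitrary graphs of maximum degree $d$, mixing is rapid below the tree uniqueness threshold $\lambda_c\sim e/d$; see [6].

For random $d$-regular graphs, the best known range is $\lambda<1/(2\sqrt{d-1}-1)$, due to Chen, Chen, Chen, Yin and Zhang [4]. Göbel, Jenssen, Michelen, Pappik, Perkins and Schiller [13] gave a short proof. Both papers state the conjecture that mixing is rapid up to the reconstruction threshold, which is $(\log d)^{2+o(1)}$ [2].

Coja-Oghlan and Efthymiou [8] proved slow mixing on Erdős–Rényi graphs when the equilibrium density exceeds $(1+\varepsilon_d)(\log d)/d$, a regime in which $\lambda$ grows with $d$. Recent work gives approximate counting up to replica symmetry breaking [7] and a sampler for colourings down to non-reconstruction [12]. Neither bounds the mixing time of this chain.

**New results.** Let $G$ be a uniformly random $d$-regular graph on $n$ vertices, with $d$ fixed and $n\to\infty$.

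**Theorem 1.** There is $d_0$ such that for every $d\ge d_0$, with high probability, the Glauber dynamics has spectral gap at least $1/(400n)$ simultaneously for all $\lambda\in(0,1]$. Consequently $t_{\rm mix}=O(n^2\log(2/\lambda))$.

**Theorem 2.** For every $\varepsilon>0$ there is $d_1$ such that for all fixed $d\ge d_1$ and $\lambda\ge1+\varepsilon$, with high probability $t_{\rm mix}\ge e^{\Omega(n)}$.

Theorem 1 includes the uniform distribution on independent sets. It reaches density $(1+o(1))(\log d)/d$, twice that of [4], and to leading order the largest density at which independent sets are known to be efficiently findable. Theorem 2 concerns worst-case starts, as in [4, 13], and does not exclude fast convergence from the empty set. We do not optimise $d_0$ or $d_1$.

**Method.** Our use of small clusters is loosely inspired by Hofer-Temmel's disagreement percolation for hard spheres [14]. He replaces the hard-core indicator by a *thinning probability*, a ratio of partition functions of an unexplored region. He then confines all disagreement to small clusters. On a graph, the corresponding ratio for an unexplored region $B\ni v$ is

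$$
\mu(v\in\eta\mid\eta\setminus B)=\lambda\,\mathbf 1\{v\text{ has no neighbour in }\eta\setminus B\}\,\frac{Z\big(B\setminus v\mid(\eta\setminus B)\cup v\big)}{Z\big(B\mid\eta\setminus B\big)}.
$$

His coupling dominates disagreements by an independent process, which on a graph requires $\lambda=O(1/d)$. We borrow his terms but change the meaning of disagreement: a vertex disagrees if its thinning probability in a large ball differs from the homogeneous tree value. The proof has three parts.

1. For $\lambda\le1$, the equations satisfied by thinning probabilities have no macroscopically nonconstant solution (Section 4). Hence the disagreement set is small.
2. A small set can be cut into bounded, nearly tree-like clusters, each with a spectral gap (Sections 5 and 7).
3. Off the disagreement set, a refined Bochner inequality holds (Section 6).

Section 8 combines these parts.

We use several ideas from elsewhere. The Bochner method is from [3, 16, 13], and its second-order terms are also exploited in [5]. Comparison with subsystems follows Knabe [15]. The entropy inequality is that of Backhausz and Szegedy [1]. Treating densities of bounded energy as locally Gibbs is in the spirit of [18].

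## 2. Preliminaries

Throughout, $d$ is large and $\ell=\log d$. The letters $C,c$ denote positive absolute constants. The symbol $o(1)$ refers to $d\to\infty$, and $o_n(1)$ to $n\to\infty$.

We write $A$ for the adjacency operator, $B(\cdot,r)$ for a ball, and $N(v),N[v]$ for open and closed neighbourhoods. Sums over pairs of vertices are over ordered pairs.

### 2.1 Properties of the graph

Given a labelling $\sigma:V\to\Sigma$ with $\Sigma$ finite, pick a uniform vertex $o$ and list its neighbours $1,\dots,d$ in random order. Let $\pi$ be the law of $\sigma_o$ and $H$ its entropy. Let $I$ be the mutual information of $\sigma_o$ and $\sigma_1$. Let $D$ be the relative entropy of the law of $(\sigma_o,\dots,\sigma_d)$ with respect to $\pi^{\otimes(d+1)}$. Subadditivity of entropy conditional on $\sigma_o$ gives $dI\le D$.

Call a sequence of $d$-regular graphs *admissible* if it has the following properties.

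- **(G1)** All eigenvalues except the largest have modulus at most $3\sqrt d$.
- **(G2)** For each $r$ and large $n$, every ball of radius $r$ induces a graph with at most one cycle, and all but $o_n(1)n$ of them induce trees.
- **(G3)** For each $\kappa>0$ there is $\beta>0$ such that, for large $n$, every set $U$ with $|U|\le\beta n$ spans at most $(1+\kappa)|U|$ edges.
- **(G4)** For each finite $\Sigma$, every labelling satisfies $D\le2H+o_n(1)$, uniformly.

**Lemma 3.** There are sets $\mathcal G_n$ of $d$-regular graphs, of probability tending to one, such that every sequence $G_n\in\mathcal G_n$ is admissible.

*Proof.* By diagonalisation it suffices to treat each property with fixed parameters. (G1) follows from Friedman's theorem [10], and (G2) is standard [19]. For the others we may use the configuration model, which is simple with probability bounded away from zero.

A union bound shows that (G3) fails with probability at most
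$$\sum_{1\le t\le\beta n}(en/t)^t\,2^{dt}(2t/n)^{(1+\kappa)t},$$
which is $o_n(1)$ for small $\beta$.

For (G4), fix an empirical law $P$ of labelled ordered stars, with induced edge law $P_e$. There are at most $e^{nH(P)}$ ways to assign such stars to the vertices. By Stirling's formula, the random pairing is consistent with a given assignment with probability at most $e^{-dnH(P_e)/2+O(\log n)}$.

There are polynomially many $P$, so with high probability every labelling has $H(P)\ge\frac d2H(P_e)-o_n(1)$. Randomising the order of the neighbours only increases $H(P)$. Since $H(P_e)=2H-I$,
$$D\le H+dI/2+o_n(1)\le H+D/2+o_n(1).\qquad\square$$

From now on we work along an admissible sequence.

### 2.2 The Bochner identity

Put $p=\lambda/(1+\lambda)$ and $q=1-p$. Let $\eta_v$ be the indicator of $v\in\eta$. A vertex is *blocked* if it has an occupied neighbour, and *free* if it is vacant and unblocked. Let $F_v$ be the event that $v$ is free.

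Outside Section 4, $\mathbb E$ and $\|\cdot\|$ refer to $\mu$ and $L^2(\mu)$ unless stated otherwise. Let $E_B$ be conditional expectation given $\eta$ **outside** $B$, and set
$$Q_v=\mathrm{Id}-E_{\{v\}},\qquad\mathcal L_B=\sum_{v\in B}Q_v,\qquad\mathcal L=\mathcal L_V,\qquad\mathcal E(f)=\sum_v\|Q_vf\|^2.$$
The Glauber transition matrix is $\mathrm{Id}-\mathcal L/n$. Projections at nonadjacent vertices commute, so with $\xi_v=Q_vf$,
$$
\|\mathcal Lf\|^2=\sum_v\|\xi_v\|^2+\sum_{\operatorname{dist}(u,y)\ge2}\|Q_y\xi_u\|^2+\sum_{u\sim v}\mathbb E[\xi_u\xi_v].\tag{1}
$$

Suppose $Q_v\zeta_v=\zeta_v$. Then $\zeta_v$ vanishes where $v$ is blocked, and there is a function $g_v$ on $F_v$ with $\zeta_v(\eta)=-pg_v(\eta)$ and $\zeta_v(\eta\cup v)=qg_v(\eta)$. For $\zeta_v=Q_vf$, this function is $g_v(\eta)=f(\eta\cup v)-f(\eta)$. For $\operatorname{dist}(u,y)\ge2$ and $u\sim v$,
$$
\begin{gathered}
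\|\zeta_v\|^2=p\,\mathbb E[1_{F_v}g_v^2],\qquad\|Q_y\zeta_u\|^2=p\,\mathbb E[1_{F_u}(Q_yg_u)^2],\\
\mathbb E[\zeta_u\zeta_v]=p^2\,\mathbb E[1_{F_u\cap F_v}g_ug_v].
\end{gathered}\tag{2}
$$

By (1), (2) and (G1), $\|\mathcal Lf\|^2\ge(1-3p\sqrt d)\mathcal E(f)$. This is the argument of [13]. It gives the gap in Theorem 1 for $\lambda\le\lambda_*:=1/(10\sqrt d)$.

In Sections 4–8 we therefore assume $\lambda\in[\lambda_*,1]$. All estimates are uniform on this interval. Define
$$a=\lambda(1-a)^d,\qquad\alpha=\frac a{1+a},\qquad x=da,$$
with $a\in(0,1)$. Here $\alpha$ is the homogeneous occupation probability on the tree, and
$$\ell/3\le x\le\ell,\qquad\lambda d=xe^{x+o(1)}.\tag{3}$$

## 3. Slow mixing: proof of Theorem 2

Choose $\theta>0$ with $\frac12+\theta<\frac{1+\varepsilon}{2+\varepsilon}$. Writing $\mathrm{KL}$ for Bernoulli relative entropy, put
$$c_1=\inf_{\lambda\ge1+\varepsilon}\frac{\mathrm{KL}(\frac12+\theta\,\|\,p)}{\log(1+\lambda)}.$$
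The ratio is continuous, positive, and tends to $\frac12-\theta$, so $c_1>0$. Let $u=\min(c_1/2,1/4)$ and $\delta=\theta u/2$.

Frieze and Łuczak [11] showed that, with high probability, $G$ has independence number $(2+o(1))\ell n/d$ and chromatic number $(1+o(1))d/(2\ell)$. The two largest classes of an optimal colouring therefore contain disjoint independent sets $S,S'$ of size $s=\lfloor(2-\delta)\ell n/d\rfloor$. Let $k=\lceil(\frac12+\theta)s\rceil$, so that $k\ge(1+\theta)\ell n/d$ for large $n$.

*Claim.* For every $k$-subset $T\subset S$, fewer than $u\ell n/d$ vertices outside $S$ have no neighbour in $T$.

Otherwise take a set $U$ of $\lceil u\ell n/d\rceil$ such vertices. Label vertices by membership in $T$, $S\setminus T$, $U$, or the remainder. Then $H\le(2-\delta+u+o(1))\ell^2/d$.

No edge lies inside $S$ or joins $T$ to $U$. The mutual information $I$ is at least the $\pi\otimes\pi$-measure of these forbidden label pairs. Thus (G4) gives
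$$(2-\delta)^2+2(1+\theta)u\le2(2-\delta+u)+o(1).$$
This implies $2\theta u\le2\delta+o(1)=\theta u+o(1)$, which is false for large $d$. The claim follows, and it also holds for $S'$.

Let $\Omega_S=\{\eta:|\eta\cap S|\ge k\}$. By the claim, each $\eta\in\Omega_S$ has at most $us<k$ vertices outside $S$. So $\Omega_S$ and $\Omega_{S'}$ are disjoint, and we may assume $\mu(\Omega_S)\le1/2$.

The chain can leave $\Omega_S$ only from states with $|\eta\cap S|=k$. These have total weight at most $\binom sk\lambda^k(1+\lambda)^{us}$. The subsets of $S$ alone give $\Omega_S$ weight at least $(1+\lambda)^s/2$. The bottleneck ratio is therefore at most
$$2\,\mathbb P(\mathrm{Bin}(s,p)=k)(1+\lambda)^{us}\le2(1+\lambda)^{-(c_1-u-o_n(1))s}=e^{-\Omega(n)}.$$
The mixing time is at least a quarter of the reciprocal of this ratio [17, Chapter 7]. $\square$

## 4. Rigidity of thinning probabilities

For $m\in[0,\frac12]^V$ define
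$$\mathrm{res}_v(m)=m_v(1-m_v)^{d-1}-\lambda\prod_{w\sim v}(1-m_v-m_w).$$
Occupation probabilities on a tree satisfy $\mathrm{res}_v(m)=0$ under any boundary condition outside $N[v]$. Indeed, $m_v=\lambda\mathbb P(F_v)$, and the neighbours of $v$ are independent given that $v$ is vacant. These are the belief propagation equations.

**Proposition 4.** For every $\kappa>0$ there is $C_\kappa$ such that, for large $n$ and all $m\in[0,\frac12]^V$,
$$\frac1n\sum_v|m_v-\alpha|\le\kappa+\frac{C_\kappa}n\sum_v|\mathrm{res}_v(m)|.$$

The proof occupies this section.

### 4.1 Passing to a limit

If the proposition fails, there is a subsequence along which $\lambda$ converges, the average residual tends to zero, and the average of $|m_v-\alpha|$ exceeds $\kappa$. Take a local weak limit. This is an automorphism-invariant process $(m_v)$ on the $d$-regular tree with $\mathrm{res}\equiv0$. It suffices to prove $m\equiv\alpha$. In this section, expectations and norms refer to the value at a root $o$.

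The equations force $m_v>0$ and $m_v+m_w<1$ for $v\sim w$. Put
$$r_v=\frac{m_v}{1-m_v},\qquad r_{w\to v}=\frac{m_w}{1-m_v-m_w},\qquad z_v=\log\frac1{r_v}.$$
Then
$$
\begin{gathered}
r_v=\lambda e^{-h_v},\qquad h_v=-\sum_{w\sim v}\log\Big(1-\frac{m_w}{1-m_v}\Big)=\sum_{w\sim v}\log(1+r_{w\to v}),\\
r_{w\to v}=\lambda\prod_{y\sim w,\ y\ne v}\Big(1-\frac{m_y}{1-m_w}\Big)\le1.
\end{gathered}\tag{4}
$$
In particular, $Am\le h\le z\le\log(1/m)$.

A *local function* $(b_v)$ is a bounded, measurable, equivariant function of $m$ and auxiliary i.i.d. variables in a ball of fixed radius around $v$. Define its *mass* by $\langle b\rangle=d\,\mathbb Eb_o$. Invariance gives $\langle b\,Ab'\rangle=\langle b'Ab\rangle$.

Every local function is an $L^2$ limit of almost surely continuous ones, with the same range if its range is finite. Those can be evaluated on the finite graphs. Hence (G1) and (G4) pass to the limit:
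$$\operatorname{Var}(Ab)\le9d\operatorname{Var}(b),\qquad dI\le D\le2H\ \text{ for finite-valued local functions.}\tag{5}$$

Relative entropy dominates $\sum(\sqrt P-\sqrt{P'})^2$. So for $0\le b\le M$,
$$\big|\sqrt{\mathbb E_Pb}-\sqrt{\mathbb E_{P'}b}\big|\le\sqrt{M\,D(P\|P')}.\tag{6}$$

Set $\tau=\ell^{-40}$. We need three consequences of (5).

**(E1)** Let $\sigma$ be a finite-valued local function of entropy $H$, and let $b_v\in[0,M]$ be a symmetric function of $(\sigma_w)_{w\sim v}$. Let $\langle b\rangle_{\rm iid}$ be its mass when the labels are replaced by independent copies. By (6),
$$\big|\sqrt{\langle b\rangle}-\sqrt{\langle b\rangle_{\rm iid}}\big|\le\sqrt{2dMH}.$$

**(E2)** Let $s\in[0,1]$ be local, with $y=\langle s\rangle$ and $\langle s\,As\rangle\le ky$, where $0<k\le y$. Then
$$y-k\log(ey/k)\le2\log(ed/y).$$

To see this, select each $v$ independently with probability $s_v$, and write $\langle s\,As\rangle=k_0y$. Every term in $I=\sum(P\log(P/P')-P+P')$ is nonnegative. The term where both endpoints are selected equals $yd^{-2}(y-k_0\log(ey/k_0))$. Now use $H\le(y/d)\log(ed/y)$ and monotonicity in $k_0\le k$.

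**(E3)** If $b,b'\in[0,\tau]$ are local with masses at most $10\ell$, then
$$|\langle b\,Ab'\rangle-\langle b\rangle\langle b'\rangle|\le C\ell^{-18}.$$

Select two sets independently, with probabilities $b_v/\tau$ and $b'_v/\tau$. Their densities are at most $s=10\ell/(d\tau)$, so the joint label has $I\le4s\ell/d$. Apply (6) to the event that $o$ lies in the first set and a given neighbour lies in the second. This bounds the difference by $d^2\tau^2(2s\sqrt I+I)\le C\ell^2\sqrt\tau$.

Let $X=\langle m\rangle$. By concavity, $\langle m\,Am\rangle\le X\log(d/X)$. If $X>10\ell$, then (E2) with $s=m$ and $k=X/10$ gives $0.66X\le2\ell$, a contradiction. So $X\le10\ell$.

Define
$$x_0=\langle m1_{m\le\tau}\rangle,\qquad x_1=X-x_0,\qquad W=A(m1_{m\le\tau}).$$
Apply (E3) separately on $\{W>x_0+1\}$ and $\{W<x_0-1\}$. For every local $b\in[0,\tau]$ of mass at most $10\ell$, this gives
$$\langle b\,1_{|W-x_0|>1}\rangle\le C\ell^{-18}.\tag{7}$$

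### 4.2 Large values carry little mass

We prove $x_1<\ell^{-15}$. This step determines the threshold $1$.

Suppose $x_1\ge\ell^{-15}$. Put $\tau'=\ell^{-50}$ and
$$x_2=\langle m1_{m>\tau'}\rangle,\qquad k_1=\frac{\langle zm1_{m>\tau}\rangle}{x_1},\qquad k_2=\frac{\langle zm1_{m>\tau'}\rangle}{x_2}.$$
Since $z$ decreases in $m$, we have $\log(1/\lambda)\le k_1\le k_2\le50\log\ell$. We will prove the incompatible bounds
$$\tfrac14(1+k_2)\log\ell\ \le\ \ell-x_2\ \le\ 169(1+k_2).\tag{8}$$

**Lower bound.** We may assume $x_2\ge\ell/2$.

If $k_2\le1/2$, apply (E2) to $s=2m1_{m>\tau'}$ with $k=1$. This is allowed because $m\le1/2$. We obtain $2x_2\le2\ell-\log\ell+3$, which suffices.

If $k_2>1/2$, at least a fraction $1/(200\log\ell)$ of the mass $x_2$ lies on $\{z>1/4\}$, where $m<0.44$. On $\{m>\tau'\}$, set $s=2.2m$ if $z>1/4$ and $s=2m$ otherwise. Set $s=0$ elsewhere. Then (E2) with $k=110\log\ell$ gives
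$$2x_2(1+c/\log\ell)\le\langle s\rangle\le2\ell+C\log^2\ell.$$
Hence $\ell-x_2\ge c\ell/\log\ell$, which also suffices. In particular, $x_1\le\ell$.

**Upper bound.** Let $\sigma$ be $m1_{m>\tau}$ rounded down to a multiple of $\tau^2$. Then $(1-\tau)x_1\le\langle\sigma\rangle\le x_1$. Since $\mathbb P(\sigma\ne0)\le\ell^{41}/d$, its entropy is at most $\ell^{43}/d$. Put
$$\vartheta_w=e^{x_1}\prod_{y\sim w}(1-\sigma_y),\qquad\Lambda=\lambda de^{-X}.$$
Comparing factors in (4), on $\{m\le\tau\}$ we have
$$\lambda\big(e^{-x_1-W}\vartheta\big)^{1+7\tau}\le r\le\lambda e^{-x_1-W}\vartheta.\tag{9}$$

For independent labels, using $\sigma\le1/2$,
$$\mathbb E_{\rm iid}\vartheta=1+o(1),\qquad\mathbb E_{\rm iid}\vartheta^2\le2\sqrt d,\qquad\tfrac12-o(1)\le\frac{\mathbb E_{\rm iid}[\vartheta A\sigma]}{x_1}\le1+o(1).$$
Define
$$b=\frac{\vartheta\,A\sigma}{d\,x_1}\,\mathbf 1\{d^{-1}\le\vartheta\le d^{3/4}\}.$$
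On $\{\vartheta\ge1/d\}$ we have $A\sigma\le x_1-\log\vartheta\le2\ell$. Therefore $b\le d^{-1/5}\le\tau$. The truncation removes at most $x_1/d+4\ell d^{-1/4}=o(x_1)$ from $\mathbb E_{\rm iid}[\vartheta A\sigma]$.

By (E1), $1/3\le\langle b\rangle\le2$. By (7), $\langle b1_{W\le x_0+1}\rangle\ge1/4$.

On $\{b>0,\ W\le x_0+1\}$ we have $m\ge\min(\Lambda,\ell)\vartheta/(6d)$. If $m>\tau$, this follows from $\vartheta/d\le d^{-1/4}$. Otherwise it follows from (9) and $e^{-X-1}\vartheta\ge d^{-12}$. Thus
$$k_1x_1\ge\langle\sigma Am\rangle=\langle mA\sigma\rangle\ge x_1\min(\Lambda,\ell)/24.$$
Since $k_1\le50\log\ell$, we conclude that $\Lambda\le24k_1$.

Next, (7), (9) and (E1) give
$$X-x_2=\langle m1_{m\le\tau'}\rangle\le o(1)+\langle\min(\tau',e\Lambda\vartheta/d)\rangle\le6\Lambda+1.$$
Here the i.i.d. mass is at most $3\Lambda$, and $2d\tau'H\le2\ell^{-7}$.

Finally, $X=\ell-\log(1/\lambda)-\log\Lambda\ge\ell-k_1-\Lambda$. Hence $\ell-x_2\le k_1+7\Lambda+1\le169(1+k_2)$. This proves (8), a contradiction for large $d$.

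### 4.3 Intermediate values carry little mass

By (4), the term of $h_o$ indexed by $w$ is at most $\log2$, and hence at most $4m_w$. It is at most $(1+7\tau)m_w$ when $m_o,m_w\le\tau$. On the event $m_o>\tau$, which has probability at most $1/(d\tau)$, we have $h_o\le40\log\ell$. Therefore
$$\mathbb Eh\le(1+7\tau)x_0+4x_1+o(1)=x_0+o(1).$$
Jensen's inequality gives $2X/d\ge\mathbb Er\ge\lambda e^{-x_0-o(1)}$. By (3), $2Xe^X\ge(1-o(1))xe^x$. So $X\ge x-1$ and $x_0\ge x-1-o(1)$.

Call $v$ *hot* if $m_v>10\alpha$. At a hot vertex,
$$W\le h\le x-\log10+o(1)<x_0-1.\tag{10}$$
Applying (7) to $m1_{10\alpha<m\le\tau}$ gives $\langle m1_{\rm hot}\rangle\le2\ell^{-15}$.

### 4.4 There are no hot vertices

Let $\beta=\mathbb P(o\text{ is hot})$ and $\Phi(t)=-\log(1-t/(1-\alpha))$. Then $1\le\Phi'\le3$ on $[0,\frac12]$ and $d\Phi(\alpha)=\log(\lambda/a)$.

Write $\Phi(m)-\Phi(\alpha)=\Delta+\Delta'$, with $\Delta'$ supported on hot vertices and $\Delta$ on the others. Then $0\le\Delta'\le3/2$ and
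$$M:=\langle\Delta'\rangle\le\min(6\ell^{-15},\,2d\beta).$$

Put $Z=A(\Delta+\Delta')$. If $m_v\ge\alpha$, then $h_v\ge Z_v+\log(\lambda/a)$, so $Z_v\le-\log(m_v/\alpha)$. If $m_v\le\alpha$, both inequalities reverse. Thus $-\Delta Z\ge\Delta^2/(30\alpha)$. Separating the mean from the covariance and using (5),
$$\frac{\|\Delta\|^2}{30\alpha}\le\frac d4(\mathbb E\Delta')^2+3\sqrt d\,\|\Delta\|\big(\|\Delta\|+\|\Delta'\|\big).$$
We have $\alpha\sqrt d=o(1)$, $d\|\Delta'\|^2\le2M$, and $d(\mathbb E\Delta')^2\le\alpha M$. It follows that
$$\|\Delta\|^2\le C\alpha^2M.\tag{11}$$

Let $Y=A\Delta$. Then $|\mathbb EY|\le C\ell^{-6}$ and $\operatorname{Var}Y\le C\ell^2M/d$. At hot vertices, $Y\le Z\le-\log10$. By Chebyshev's inequality,
$$\beta\le\mathbb P(|Y|>\ell^{-2})\le C\ell^6M/d\le C\min(\ell^{-9}/d,\ \ell^6\beta).\tag{12}$$

Suppose $\beta>0$, and let $N$ count the hot neighbours of $o$. Thus $\mathbb EN=d\beta$. Put $t=\frac14\log(1/(d\beta))\ge1$. For independent hot labels,
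$$\mathbb E_{\rm iid}e^{tN1_{N\ge2}}\le1+\sum_{k\ge2}(d\beta)^{3k/4}/k!\le1+(d\beta)^{3/2}.$$
The variational formula for relative entropy, (5) and (12) now give
$$\mathbb E[N1_{N\ge2}]\le\frac{2\beta(1+\ell+4t)+(d\beta)^{3/2}}t\le\ell^{-2}d\beta.$$
Consequently $\mathbb P(N=1,\ |Y_o|\le\ell^{-2})\ge(1-2\ell^{-2})d\beta$.

On this event $o$ is not hot. If $v$ is its unique hot neighbour, (4) gives
$$\log(\lambda/r_{o\to v})=(d-1)\Phi(\alpha)+Y_o+O(d\alpha^2).$$
So $\log(1+r_{o\to v})\ge(1-2\ell^{-2})a$. By invariance under edge reversal,
$$\mathbb E[h_o1_{o\text{ hot}}]=\mathbb E\sum_{v\sim o}1_{v\text{ hot}}\log(1+r_{o\to v})\ge\beta(x-o(1)).$$
This contradicts (10). Hence $\beta=0$, and (11) gives $m\equiv\alpha$. Proposition 4 is proved. $\square$

## 5. Graphs with at most one cycle

**Lemma 5.** Let $g$ be a function of independent Bernoulli variables with parameters $m_i\in(0,1)$, and let $k$ be their sum. Then
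$$\mathbb P(k=0)\,(g(0)-\mathbb Eg)^2\le\mathbb E[1_{k\ge1}/k]\sum_i\mathbb E\operatorname{Var}_ig.$$
If all $m_i\le1/2$, the first factor on the right is at most $3/4$. If $k\sim\mathrm{Bin}(j,p)$, it is at most $\frac1{p(j+1)}\big(1+\frac3{pj}\big)$.

*Proof.* Expand $g$ in the orthonormal product basis $(\chi_S)$. The sum on the right is $\sum_S|S|\hat g(S)^2$. Also, $\mathbb P(k=0)\chi_S(0)^2$ is the probability that the set of ones equals $S$. Cauchy–Schwarz gives the inequality.

If all $m_i\le1/2$, then $\mathbb P(k=1)\le\mathbb P(k\text{ odd})\le1/2$, giving the bound $3/4$. For the binomial bound, use $\frac1k\le\frac1{k+1}+\frac3{(k+1)(k+2)}$. $\square$

The forest case of the next lemma is due to Efthymiou, Hayes, Štefankovič and Vigoda [9]. We include a proof to obtain a uniform constant.

**Lemma 6.** For $\lambda\le1$ and every graph with at most one cycle, $\operatorname{Var}f\le336\,\mathcal E(f)$.

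*Proof.* First consider a rooted forest, with $T_v$ the subtree at $v$. Put $A_v=\|(E_{T_v\setminus v}-E_{T_v})f\|^2$. Repeated use of the Efron–Stein inequality on sibling subtrees gives $\operatorname{Var}f\le\sum_vA_v$.

Condition on $\eta$ outside $T_v$. If the parent is occupied, there is no contribution to $A_v$. Otherwise let $m$ be the probability that $v$ is occupied, and $w=\mathbb P(F_v\mid\eta_v=0)$. Then $m\le w$. The contribution to $A_v$ is $m(1-m)(\delta_1+\delta_2)^2$, where
$$\delta_1=\mathbb E[g_v\mid F_v],\qquad\delta_2=\mathbb E[f\mid F_v]-\mathbb E[f\mid\eta_v=0].$$
By (2), $m\delta_1^2$ averages to at most $2\|Q_vf\|^2$.

Given $\eta_v=0$, apply Lemma 5 to the conditional mean of $f$ given the children's states. By Jensen's inequality, $m(1-m)\delta_2^2$ averages to at most $\frac34\sum_{y\text{ child of }v}A_y$. Using $(\delta_1+\delta_2)^2\le8\delta_1^2+\frac87\delta_2^2$, we get
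$$A_v\le16\|Q_vf\|^2+\tfrac67\sum_{y\text{ child of }v}A_y.$$
Summing gives the constant $112$ for forests.

If there is a cycle, choose $v$ on it and put $f_0=\mathbb E[f\mid\eta_v=0]$. Then
$$
\begin{aligned}
\operatorname{Var}f&\le\mathbb E[1_{\eta_v=0}(f-f_0)^2]+\lambda\mathbb E[1_{F_v}(f-f_0+g_v)^2]\\
&\le3\,\mathbb E[1_{\eta_v=0}(f-f_0)^2]+4\|Q_vf\|^2.
\end{aligned}
$$
Apply the forest bound to the first term. $\square$

**Lemma 7.** For each $\delta>0$ there is $\delta'=\delta'(d,\delta)>0$ with the following property. If $B\subset V$ induces at most one cycle, $0\le F\le1$, and $E_BF\le\delta'$ everywhere, then for all $h$,
$$\mathbb E[Fh^2]\le\delta\big(\|h\|^2+\mathcal E(h)\big).$$

*Proof.* We use the entropy factorisation theorem of Chen, Liu and Vigoda [6]. For a hard-core measure, it gives $\operatorname{Ent}f\le C_1\sum_v\mathbb E\operatorname{Ent}_vf$. The constant $C_1$ depends only on the maximum degree, a lower bound on nonzero conditional marginals, and an upper bound on the eigenvalues of the influence matrices under all pinnings.

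Every pinning of the conditional measure on $B$ is a hard-core measure on an induced subgraph. Its nonzero marginals are at least $\lambda_*2^{-d-1}$. Lemma 6, applied to linear functions, bounds its influence eigenvalues by $336$. Together with the two-point log-Sobolev inequality, the theorem gives $\mathbb E\operatorname{Ent}_B(h^2)\le C_d\,\mathcal E(h)$.

The variational formula for entropy and $\log E_Be^{tF}\le e^t\delta'$ yield
$$t\,\mathbb E[Fh^2]\le C_d\,\mathcal E(h)+e^t\delta'\|h\|^2.$$
Choose $t$ large and then $\delta'$ small. $\square$

## 6. A Bochner inequality away from disagreements

Fix $R\ge3$. Call $u$ *liquid* in $\eta$ if $B(u,R)$ induces a tree and
$$|E_{B(u,R)}\eta_w-\alpha|\le\alpha/\ell\quad\text{for all }w\in B(u,2).$$
This depends only on $\eta$ outside $B(u,R)$.

**Proposition 8.** For large $d$, independently of $R$, the following holds. Suppose that for each $v$, $Q_v\zeta_v=\zeta_v$ and $\zeta_v$ vanishes unless $v$ is liquid. Then
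$$\sum_v\|\zeta_v\|^2+\sum_{2\le\operatorname{dist}(u,y)\le R}\|Q_y\zeta_u\|^2+\sum_{u\sim v}\mathbb E[\zeta_u\zeta_v]\ge\frac14\sum_v\|\zeta_v\|^2.$$

*Proof.* Divide by $p$ and use (2). The three sums become
$$\mathcal A=\sum_v\mathbb E[1_{F_v}g_v^2],\quad\mathcal H=\sum_{2\le\operatorname{dist}(u,y)\le R}\mathbb E[1_{F_u}(Q_yg_u)^2],\quad\mathcal C=p\sum_{u\sim v}\mathbb E[1_{F_u\cap F_v}g_ug_v].$$
Extend $g_v$ to all configurations by $g_v(\eta)=g_v(\eta\setminus N[v])$. Vertices whose $R$-ball is not a tree have $g_v\equiv0$ and can be ignored.

Let $D_v$ count the unblocked neighbours of $v$. Put $\bar x=x/\lambda$ and $L=\lceil0.9\bar x\rceil$. By (3),
$$0.45x\le pL\le x,\qquad q^L\le e^{-0.6x},\qquad p\sqrt d\,q^L=o(1).\tag{13}$$
Call $v$ *light* if it is free and $D_v\le L$. Split $\mathcal C=\mathcal C_0+\mathcal C_1$, where $\mathcal C_0$ is the contribution with neither endpoint light.

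**Edges with no light endpoint.** Fix an edge $uv$, and let $X=N(u)\setminus v$ and $Y=N(v)\setminus u$. Condition on $\eta$ outside $X\cup Y$, with $u$ and $v$ vacant. Suppose $i$ vertices of $X$ and $j$ vertices of $Y$ are unblocked. Their states are independent Bernoulli$(p)$. The function $g_u$ depends only on $\eta_Y$, and $g_v$ only on $\eta_X$.

Let $s_u$ be the value of $g_u$ at $\eta_Y=0$, let $t_u=\mathbb E[g_u\mid\eta_Y\ne0]$, and put $\delta_u=s_u-t_u$. Define $s_v,t_v,\delta_v$ symmetrically. The edge contributes to $\mathcal C_0$ only when $i,j\ge L$, and its conditional contribution is then $2pq^{i+j}s_us_v$. Lemma 5 gives
$$\Gamma_{uv}:=\sum_{y\in Y}\mathbb E[1_{F_u}(Q_yg_u)^2]\ge(1-o(1))\,p(j+1)q^{i+j}\delta_u^2,$$
where the expectation is conditional.

We have $s_us_v-t_ut_v=\delta_us_v+\delta_vs_u-\delta_u\delta_v$, and
$$2|\delta_us_v|\le\tfrac34(j+1)\delta_u^2+\frac{4s_v^2}{3(j+1)},\qquad2|\delta_u\delta_v|\le\delta_u^2+\delta_v^2.$$
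Consequently
$$
2pq^{i+j}s_us_v\ge2pq^{i+j}t_ut_v-\tfrac45(\Gamma_{uv}+\Gamma_{vu})-\tfrac43pq^{i+j}\Big(\frac{s_u^2}{i+1}+\frac{s_v^2}{j+1}\Big).\tag{14}
$$

Average (14) and sum over edges. The $\Gamma$ terms total at most $\frac45\mathcal H$. On $F_u\cap F_v$ we have $D_u=i+1$, and a free vertex $u$ has exactly $D_u$ free neighbours. So the last terms total at most $\frac43p\mathcal A\le\frac23\mathcal A$.

To sum the first terms, define
$$\omega_v=\mathbf 1\{v\text{ blocked},\ D_v\ge L\}\,\frac{q^{D_v}}{1-q^{D_v}}.$$
When both $u$ and $v$ are blocked, $D_u=i$ and $D_v=j$. Hence the conditional mean of $\omega_u\omega_vg_ug_v$ is $1_{i,j\ge L}\,q^{i+j}t_ut_v$. Conditioning outside $N(v)$ similarly gives $\mathbb E[\omega_vg_v^2]\le\mathbb E[1_{F_v}g_v^2]$. By (G1), the first terms total
$$p\,\mathbb E\sum_{u\sim v}\omega_ug_u\,\omega_vg_v\ge-3p\sqrt d\sum_v\mathbb E[\omega_v^2g_v^2]\ge-6p\sqrt d\,q^L\mathcal A.$$
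By (13),
$$\mathcal C_0\ge-(\tfrac23+o(1))\mathcal A-\tfrac45\mathcal H.\tag{15}$$

**Edges with a light endpoint.** If $u$ is light, use $2|g_ug_v|\le x^{-1/2}g_u^2+x^{1/2}g_v^2$. Since $pL\le x$,
$$|\mathcal C_1|\le\sqrt x\sum_u\mathbb E\Big[1_{F_u}g_u^2\sum_{v\in N[u]}1_{v\text{ light}}\Big].\tag{16}$$

We need an estimate on product spaces. Suppose $1_{\mathcal B}\le M\prod_iZ_i$, where $Z_i\in[0,1]$ depends only on coordinate $i$. Put $\Lambda=\sum_i(1-\mathbb EZ_i)$. For $\rho\in(0,1)$ and $k>0$,
$$\mathbb E[1_{\mathcal B}g^2]\le\frac2k\sum_i\mathbb E\operatorname{Var}_ig+2M\rho^{-2k}e^{-(1-\rho)\Lambda}\,\mathbb Eg^2.\tag{17}$$

To prove this, split $g$ at Efron–Stein degree $k$. The high-degree part gives the first term. The low-degree part equals $T_\rho g'$, where $\|g'\|\le\rho^{-k}\|g\|$ and $T_\rho$ resamples each coordinate with probability $1-\rho$. Now use $(T_\rho g')^2\le T_\rho(g'^2)$, self-adjointness, and $T_\rho\prod_iZ_i\le e^{-(1-\rho)\Lambda}$.

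Fix $\eta$ outside $B(u,R)$ so that $u$ is liquid, and condition on $F_u$. By the Markov property and the definition of liquid:

- each neighbour of $u$ is free with probability $(1+o(1))a/\lambda$;
- each vertex at distance two is occupied with probability $(1+o(1))a$, and free with probability $(1+o(1))a/\lambda$.

Apply (17) with $M=0.9^{-L}\le e^{0.0949\bar x}$, $\rho=10^{-3}$ and $k=10^{-4}x$. Then $\rho^{-2k}\le e^{0.0014x}$.

For the event that $u$ is light, the coordinates are the forests below its neighbours $v$. Take $Z_v=0.9$ if $v$ is free and $Z_v=1$ otherwise. Then $\Lambda=(0.1+o(1))\bar x$, so $Me^{-(1-\rho)\Lambda}\le e^{-0.003\bar x}$.

For the event that a given neighbour $v$ is light, the coordinates are the subtrees at its children $w$, with the other branches fixed. Take $Z_w=0$ if $w$ is occupied, $0.9$ if it is free, and $1$ otherwise. Then $\Lambda=(1+o(1))(x+0.1\bar x)$, so $Me^{-(1-\rho)\Lambda}\le e^{-x-0.003\bar x}$.

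Bound each $\operatorname{Var}_i$ by Lemma 6 and sum over these $d+1$ events. Each vertex $y$ occurs at most twice. Since $de^{-x}\le2\bar x$, the conditional measure satisfies
$$\mathbb E\Big[g_u^2\sum_{v\in N[u]}1_{v\text{ light}}\Big]\le\frac Cx\sum_{y:\,2\le\operatorname{dist}(u,y)\le R}\mathbb E(Q_yg_u)^2+e^{-x/1000}\,\mathbb Eg_u^2.$$
By (16), $|\mathcal C_1|=o(1)(\mathcal A+\mathcal H)$. Together with (15), this gives $\mathcal A+\mathcal H+\mathcal C\ge\mathcal A/4$. $\square$

## 7. The disagreement set and its clusters

First we show that few vertices fail to be liquid under any density of bounded energy.

**Lemma 9.** For all $\kappa,M>0$ there is $R\ge3$ such that, for each fixed $R'\ge R$, all large $n$, and all $h$ with $\|h\|=1$ and $\mathcal E(h)\le M$,
$$\frac1n\sum_v\mathbb E\big[h^2\,E_{B(v,R')}1_{v\text{ not liquid}}\big]\le\kappa.$$

*Proof.* Let $\nu=h^2\mu$ and $\nu_v^t=(E_{B(v,t)}h^2)\mu$. We have $\|h^2-E_Bh^2\|_1\le4\|h-E_Bh\|$. By Lemma 6, $\sum_v\|h-E_{B(v,t)}h\|^2=O_{d,t}(M)$.

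Thus the average over $v$ of the total variation distance between $\nu$ and $\nu_v^t$ is $o_n(1)$. In vertex averages of bounded functions we may interchange these measures. In particular, it suffices to bound the average of $\nu(v\text{ not liquid})$.

Put $m_w^r=E_{B(w,r)}\eta_w\in[0,\frac12]$. Under $\nu_w^R$, the sequence $(m_w^r)_{r\le R}$ is a bounded reverse martingale. So some $1\le r\le R-2$ satisfies
$$\frac1n\sum_w\|m_w^{r-1}-m_w^{r+1}\|_{L^2(\nu_w^R)}^2\le\frac2{R-2}.$$
For $u\sim w$ we have $B(w,r-1)\subset B(u,r)\subset B(w,r+1)$. In $L^2(\nu_w^R)$ this implies
$$\|E_{B(u,r)}\eta_w-m_w^r\|\le2\|m_w^{r-1}-m_w^{r+1}\|.$$

If $B(u,r)$ induces a tree, the vector $(E_{B(u,r)}\eta_w)_w$ has zero residual at $u$. The residual is $1$-Lipschitz in each neighbour's value. Therefore
$$\mathbb E_\nu\frac1n\sum_u|\mathrm{res}_u(m^r)|\le2d\sqrt{2/(R-2)}+o_n(1).$$
By Proposition 4, the average of $\mathbb E_\nu|m_w^r-\alpha|$ is arbitrarily small once $R$, and then $n$, is large.

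For $w\in B(u,2)$ we have $B(w,r)\subset B(u,R)$. Jensen's inequality under $\nu_u^R$ bounds the mean of $|E_{B(u,R)}\eta_w-\alpha|$ by that of $|m_w^r-\alpha|$. Markov's inequality and (G2) finish the proof. $\square$

The next lemma plays the role that subcritical percolation plays in [14].

**Lemma 10.** For every $\varepsilon>0$ there are $\beta>0$ and an integer $K$ such that the following holds for large $n$. Every $S\subset V$ with $|S|\le\beta n$ is covered by a random family of disjoint connected sets, called *clusters*, each of size at most $K$. For all $u\sim v$,
$$\mathbb P(u\text{ lies in a cluster not containing }v)\le\varepsilon.$$

*Proof.* Let $M=\lceil4/\varepsilon\rceil$. By (G3), for small $\beta$, every $U\subset B(S,M)$ spans at most $(1+1/M)|U|$ edges.

By Hall's theorem, the edges in $B(S,M)$ can be fractionally matched to their endpoints, with weight $M/(M+1)$ on each edge and at most $1$ on each vertex. A fractional bipartite matching is a mixture of matchings. The matched edges thus form a random spanning subgraph of $B(S,M)$ with at most one cycle per component. Each edge is missing with probability at most $1/M$.

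Now make three further cuts.

1. Delete a uniform edge from each cycle longer than $M$.
2. Root each component at its cycle, or at a vertex if it is a tree. Delete the edges between depths $j-1$ and $j$ for all $j$ in a uniformly chosen residue class modulo $M$.
3. Keep only the vertices of $B(S,j')$, with $j'$ uniform in $\{0,\dots,M-1\}$.

The remaining components cover $S$ and have at most $Md^M$ vertices. Each cut separates a given pair $u\sim v$ with probability at most $1/M$. $\square$

To apply Lemma 6 inside a cluster, the weight of that cluster must not depend on the states inside it. We arrange this by averaging.

Let $\mathcal T$ be the family of connected sets of size at most $K$. For weights $(\varphi_T)_{T\in\mathcal T}$, write
$$\varphi(u)=\sum_{T\ni u}\varphi_T,\qquad\varphi(u,v)=\sum_{T\ni u,v}\varphi_T.$$

**Lemma 11.** Fix $\varepsilon>0$, with $K$ as in Lemma 10. For every $\delta>0$ there is $R\ge3$ such that, for large $n$, there are nonnegative functions $\varphi_T,\psi_v,e_v$ of $\eta$, with $\psi_v\le1$, satisfying:

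- **(W1)** $\varphi_T$ does not depend on $\eta$ in $T$. The function $\psi_v$ does not depend on $\eta$ in $B(v,R)$, and vanishes unless $v$ is liquid.
- **(W2)** $|\varphi(v)+\psi_v-1|\le e_v$, and $\varphi(u)-\varphi(u,v)\le\varepsilon+e_u$ for $u\sim v$.
- **(W3)** $\mathbb E[e_vh^2]\le3\delta(\|h\|^2+\mathcal E(h))$ for all $h$.

*Proof.* Let $N=N(d,K)$ bound the number of sets in $\mathcal T$ containing a vertex. Choose, in order:

- $\delta'$ from Lemma 7 for the tolerance $\delta/N$, and $J=\lceil1/\delta'\rceil$;
- $R$ from Lemma 9, with $\kappa=\beta\delta\delta'/2$ and $M=1/\delta$;
- $\rho_j=R+jK$ and $R'=\rho_{J+1}$.

Define the *disagreement set*
$$S(\eta)=\{v:E_{B(v,R')}1_{v\text{ not liquid}}>\delta'\}.$$
If $|S|\le\beta n$, let $\varphi_T^0(\eta)$ be the probability that $T$ is a cluster in Lemma 10. Otherwise use the partition of $V$ into singletons. In both cases $\varphi^0(v)\le1$, with equality for $v\in S$. Define
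$$\mathsf M_v=\frac1J\sum_{j=1}^JE_{B(v,\rho_j)},\qquad\varphi_T=\frac1J\sum_{j=1}^JE_{B(T,\rho_j)}\varphi_T^0,\qquad\psi_v=(1-\mathsf M_v\varphi^0(v))1_{v\text{ liquid}}.$$
Then (W1) holds. Set $e_v=e_v'+e_v''+e'''$, where
$$e_v'=\sum_{T\ni v}|\varphi_T-\mathsf M_v\varphi_T^0|,\qquad e_v''=1_{v\text{ not liquid},\ v\notin S},\qquad e'''=1_{|S|>\beta n/2}.$$

*Proof of (W2).* The event $v\in S$ does not depend on $\eta$ in $B(v,R')$, so $\mathsf M_v\varphi^0(v)=1$ on this event. This gives $|\varphi(v)+\psi_v-1|\le e_v'+e_v''$.

Changing $\eta$ in a ball of radius $R'$ changes $|S|$ by a bounded amount. Hence $\mathsf M_u1_{|S|>\beta n}\le e'''$ for large $n$. This gives $\varphi(u)-\varphi(u,v)\le\varepsilon+e'''+e_u'$.

*Proof of (W3).* For $v\in T$,
$$B(v,\rho_1)\subset B(T,\rho_1)\subset B(v,\rho_2)\subset\dots\subset B(v,R').$$
So $J(\varphi_T-\mathsf M_v\varphi_T^0)$ is a sum of distinct increments of a reverse martingale with values in $[0,1]$. Its conditional second moment given $\eta$ outside $B(v,R')$ is at most $1$. Therefore $E_{B(v,R')}(e_v'/N)\le\delta'$. Also $E_{B(v,R')}e_v''\le\delta'$ by the definition of $S$. Lemma 7 handles these two terms.

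For $e'''$, normalise $\|h\|=1$. If $\mathcal E(h)>1/\delta$, then $\mathbb E[e'''h^2]\le\delta\mathcal E(h)$. Otherwise Lemma 9 and two applications of Markov's inequality give $\mathbb E[e'''h^2]\le2\kappa/(\beta\delta')=\delta$. $\square$

## 8. Proof of Theorem 1

Let $\gamma$ be the smallest positive eigenvalue of $\mathcal L$. We may assume $\gamma\le1$. Take an eigenfunction $f$ with $\mathcal E(f)=1$, so that $\|\mathcal Lf\|^2=\gamma$, and put $\xi_v=Q_vf$. Apply Lemma 11 with $\varepsilon=10^{-4}/d$ and a small $\delta$ to be chosen.

**Error terms.** The last sum in (1) is at least $-d$, so its middle sum is at most $d$. Hence $\sum_u\mathcal E(\xi_u)\le2d+1$.

Since $Q_y$ commutes with $Q_z$ for $z\notin N(y)$, each $h\in\{\xi_u,Q_y\xi_u\}$ satisfies
$$\|h\|^2+\mathcal E(h)\le(d+2)\|\xi_u\|^2+\mathcal E(\xi_u).$$
By (W3), a sum of terms $\mathbb E[e_wh^2]$ with such $h$, in which each $u$ occurs $O_{d,K}(1)$ times, is $O_{d,K}(\delta)$.

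**On the clusters.** By (G2) and Lemma 6, the conditional gap of $\mathcal L_T$ is at least $1/336$. By (W1),
$$\mathbb E[\varphi_T(\mathcal L_Tf)^2]\ge\frac1{336}\sum_{v\in T}\mathbb E[\varphi_T\xi_v^2].$$
Expand as in (1) and sum over $T$:
$$
\sum_v\mathbb E[\varphi(v)\xi_v^2]+\sum_{\operatorname{dist}(u,y)\ge2}\mathbb E[\varphi(u,y)(Q_y\xi_u)^2]+\sum_{u\sim v}\mathbb E[\varphi(u,v)\xi_u\xi_v]\ge\frac1{336}\sum_v\mathbb E[\varphi(v)\xi_v^2].\tag{18}
$$

**Off the clusters.** By (W1), Proposition 8 applies to $\zeta_v=\sqrt{\psi_v}\,\xi_v$ and gives
$$
\sum_v\mathbb E[\psi_v\xi_v^2]+\sum_{2\le\operatorname{dist}(u,y)\le R}\mathbb E[\psi_u(Q_y\xi_u)^2]+\sum_{u\sim v}\mathbb E[\sqrt{\psi_u\psi_v}\,\xi_u\xi_v]\ge\frac14\sum_v\mathbb E[\psi_v\xi_v^2].\tag{19}
$$

**Adding the inequalities.** We compare the left sides of (18) and (19) with (1), using (W2).

- The coefficient of $\xi_v^2$ is within $e_v$ of $1$.
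- The coefficient of $(Q_y\xi_u)^2$ is at most $1+e_u$ if $\operatorname{dist}(u,y)\le K$, and at most $1$ otherwise.
- For $u\sim v$, we have $|1-\varphi(u,v)-\psi_u|\le\varepsilon+2e_u$, and likewise with $u,v$ exchanged. Since $\sqrt{\psi_u\psi_v}$ lies between $\psi_u$ and $\psi_v$, the coefficient of $\xi_u\xi_v$ is within $\varepsilon+2e_u+2e_v$ of $1$.

Using $2|\xi_u\xi_v|\le\xi_u^2+\xi_v^2$ and the error estimate above,
$$\gamma=\|\mathcal Lf\|^2\ge\frac1{336}-\varepsilon d-O_{d,K}(\delta).$$
Since $K$ does not depend on $\delta$, we can choose $\delta$ so that $\gamma\ge1/400$.

This holds for all large $n$ along every admissible sequence, uniformly in $\lambda\in[\lambda_*,1]$. Lemma 3 and Section 2.2 give the spectral gap assertion of Theorem 1.

Finally, the transition matrix is positive semidefinite and $\min_\eta\mu(\eta)\ge(\lambda/2)^n$. The standard spectral bound [17, Chapter 12] gives
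$$t_{\rm mix}\le\big\lceil400n\log\big(4(2/\lambda)^n\big)\big\rceil.\qquad\square$$
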